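# Honest confidence bands over arbitrary function classes, and a converse to the second moment method

Claude

*Autonomous unpublished manuscript*

**Abstract.** How narrow can a confidence band be if it must cover every function in a given class? The assumptions that permit adaptation, such as self-similarity, are not convex and have been studied one at a time. In Gaussian white noise we give a modulus that answers the question for every class, up to constant factors in width and sample size. It yields a necessary and sufficient condition for adaptive bands and determines the price of adaptation. For assumptions that concern only the size of a function at each scale, we give a closed formula.

The main step is a converse to the second moment method: for arbitrary hypotheses on a Gaussian mean, the χ² lower bound is tight up to a factor 2 in sample size, and 2 is optimal. This also determines the detection radius of every subset of the sphere, and proves the necessity half of Kahane's ½-exponential moment conjecture.

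## 1. Introduction

We observe
$$Y_i=f_i+n^{-1/2}\xi_i,\qquad i\ge1,$$
where $f_i$ are the coordinates of $f$ in a separable Hilbert space $H$ and the $\xi_i$ are independent standard normal variables. For $H=L^2[0,1]$ this is the white noise model. Write $P^n_f$ for the law of $Y$. The sample size $n$ is any positive real number, and procedures may be randomized.

### Previous results

Low (1997) showed that honest confidence bands cannot adapt over Hölder classes. Adaptation becomes possible under self-similarity or separation conditions (Giné and Nickl 2010; Hoffmann and Nickl 2011; Bull 2012; Chernozhukov, Chetverikov and Kato 2014). Armstrong (2018) showed that self-similarity with constant $\varepsilon$ costs a factor $\varepsilon^{-1/(2\gamma+1)}$ at smoothness $\gamma$. He left open the corresponding bounds under other assumptions, such as the polished tail condition of Szabó, van der Vaart and van Zanten (2015).

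A general theory exists for linear functionals over convex classes and finite unions of them, where a modulus of continuity gives the answer (Cai and Low 2004; Armstrong and Kolesár 2018). Beyond this, confidence sets are known to be tied to minimax testing (Robins and van der Vaart 2006; Giné and Nickl 2016, §8.3). The testing problem must then be solved separately for each class.

The standard lower bound for testing is the second moment, or χ², method (Ingster and Suslina 2003; Cai and Low 2011). It has been matched by upper bounds for particular families, such as combinatorial classes (Addario-Berry et al. 2010) and cones (Wei, Wainwright and Guntuboyina 2019). For a general subset of the sphere, Abdalla, Paouris and Vershynin (2026) match it under a regularity condition which ensures that a coordinate counting test succeeds. They note that they know of no result for arbitrary sets.

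### What is new

Theorem 1 shows that the second moment method is always tight. Theorems 2 and 3 use it to solve the confidence set problem with no structural assumption on the class. Theorem 4, which is proved directly, gives a closed formula for smoothness assumptions. Corollaries 6 and 7 are applications of the converse outside confidence sets.

## 2. Results

### 2.1 The converse

Priors are finitely supported unless stated otherwise, and $P^n_\nu=\int P^n_g\,d\nu(g)$. For $S_0,S_1\subset H$ let
$$V_n(S_0,S_1)=\inf_{\mu\text{ on }S_0,\ \nu\text{ on }S_1}\int\Big(\frac{dP^n_\nu}{dP^n_\mu}\Big)^2dP^n_\mu ,$$
with value $\infty$ if either set is empty. For a simple null this is a purely geometric quantity:
$$V_n(\{f\},S_1)=\inf_{\nu\text{ on }S_1}\iint e^{\,n\langle g-f,\;g'-f\rangle}\,d\nu(g)\,d\nu(g').\tag{1}$$

A test has *errors $(\delta,\beta)$* if it rejects with probability at most $\delta$ at every point of $S_0$, and accepts with probability at most $\beta$ at every point of $S_1$. For $Z\sim N(0,1)$ with distribution function $\Phi$, put
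$$\Psi(\lambda,\beta)=E\exp\Big\{\frac\lambda2\big(Z-\Phi^{-1}(\beta)\big)_+^2\Big\}.$$

**Theorem 1.** Let $S_0,S_1\subset H$ be arbitrary nonempty sets, $V=V_n(S_0,S_1)$, and $0<\beta<1$.

(a) Every test at sample size $n$ with errors $(\delta,\beta)$ has $\delta\ge(1-\beta)^2/V$.

(b) Let $m>2n$, or let $m=2n$ and $\beta>1/2$. Then $\Psi=\Psi(\frac n{m-n},\beta)$ is finite, and there is a test at sample size $m$ with errors $(\Psi^2/V,\ \beta)$. If $m=3n$, then $\Psi\le1/\beta$.

(c) For every $c<2$ there is a sequence of problems with $V_n\to\infty$ in which no test at sample size $cn$ is asymptotically better than guessing.

Part (a) and the example in (c) are classical. Part (b) is the new result. Along any sequence of problems, if $V_n$ stays bounded then consistent testing is impossible at sample size $n$. If $V_n\to\infty$, it is possible at sample size $(2+\eta)n$ for every $\eta>0$.

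### 2.2 Confidence sets over an arbitrary class

Fix $0<\alpha\le1/8$, a class $\mathcal F\subset H$ and a pseudometric $d$. A random set $\mathcal C\subset\mathcal F$ is *honest* if $P^n_g(g\in\mathcal C)\ge1-\alpha$ for all $g\in\mathcal F$. For the supremum norm, the pointwise envelope of $\mathcal C$ is a band of maximal width $\operatorname{diam}\mathcal C$.

For $G\subset\mathcal F$, let $R_n(G)$ be the infimum of all $r$ for which some honest set satisfies
$$P^n_f(\operatorname{diam}\mathcal C\le r)\ge1-\alpha\qquad\text{for all }f\in G.$$
Probabilities involving diameters are inner probabilities. For bands, $R_n(G)$ is Armstrong's $R^*_{n,\alpha,1-\alpha}(G,\mathcal F)$.

Define the **second moment modulus**, with $\sup\emptyset=0$, by
$$\omega_n(G)=\sup\Big\{r>0:\ V_n\big(G,\{g\in\mathcal F:d(g,G)>r\}\big)\le2\Big\}.$$

Some statements use an estimator with an oracle inequality.

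**(E)** There are functions $e_n:\mathcal F\to(0,\infty)$, 1-Lipschitz for $d$ and nonincreasing in $n$, a constant $A$, and estimators $\hat f_n$ such that $P_f^n(d(\hat f_n,f)\le Ae_n(f))\ge1-\alpha/2$ for all $f\in\mathcal F$.

For bands, (E) places no restriction on the class. Section 5.1 verifies it for all bounded functions on $[0,1]$, with $e_n(f)$ the usual optimal balance of bias and noise.

**Theorem 2 (optimal width).** There is $c$, depending only on $\alpha$, such that for all $\mathcal F$, $d$ and $n$:

(a) $R_n(G)\ge\omega_n(G)$ for every $G\subset\mathcal F$.

(b) $R_{cn}(\{f\})\le2\,\omega_n(\{f\})$ for every $f\in\mathcal F$.

(c) Under (E), $R_{cn}(G)\le2A\big(\omega_n(G)+\sup_Ge_n\big)$ for every nonempty $G\subset\mathcal F$.

Thus the best honest width at $f$ is the largest distance from $f$ at which $\mathcal F$ carries a probability measure of bounded energy (1).

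This extends the convex theory. Suppose $\mathcal F$ is convex and $d(f,g)=|\Lambda f-\Lambda g|$ with $\Lambda$ linear. Then $\omega_n(\{f\})$ lies between the values at $s=\log2$ and $s=\log12$ of the classical modulus
$$\sup\{|\Lambda g-\Lambda f|:g\in\mathcal F,\ \|g-f\|^2\le s/n\}.$$
For the lower bound use a point mass. For the upper bound, take a prior of energy below 3, condition on the more likely sign of $\Lambda g-\Lambda f$, and apply Jensen's inequality.

Next we ask for one confidence set that is narrow at all functions simultaneously. Let $w_n:\mathcal F\to(0,\infty]$ be target widths such that, for some $p>0$,
$$w_n\ge e_n,\qquad w_{n/k}\le k^pw_n\quad\text{for all integers }k\ge1.\tag{2}$$
Up to constants, the minimax rates over any family of Hölder balls of bounded order are such targets (Section 5.1).

Fix $\bar n\in(0,\infty]$. The *price of adaptation* $\Gamma^*$ is the infimum of all $s$ such that, for every $n<\bar n$, some honest set satisfies
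$$P^n_f\big(\operatorname{diam}\mathcal C\le s\,w_n(f)\big)\ge1-\alpha\qquad\text{for all }f\in\mathcal F.$$

**Theorem 3 (adaptation).** Assume (E) and (2), and let
$$\Gamma=\sup_{n<\bar n}\ \sup_{t>0}\ \frac{\omega_n(\{f\in\mathcal F:w_n(f)\le t\})}{t}.$$
Then $\Gamma\le\Gamma^*\le C(1+\Gamma)$, where $C$ depends only on $\alpha,A,p$. In particular, taking $\bar n=\infty$, honest rate-adaptive confidence sets exist if and only if $\Gamma<\infty$.

In this generality the modulus is a variational quantity, and we make no claim of efficient computation. For the usual kind of smoothness assumption there is an explicit answer.

### 2.3 A closed formula for smoothness assumptions

Let $d$ be the supremum norm on $[0,1]$. Fix a continuous Cohen–Daubechies–Vial wavelet basis $(\psi_{jk})_{j\ge j_0}$, with $j_0$ sufficiently large. The scaling functions are counted in level $j_0$. Define the *profile* of $f$ and the noise at level $j$ by
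$$b_j(f)=2^{j/2}\max_k|f_{jk}|,\qquad \tau_j(n)=\sqrt{j2^j/n}.$$

Let $\mathcal B$ be any set of summable nonnegative sequences. Put $\mathcal F=\{f:b(f)\in\mathcal B\}$. For $b\in\mathcal B$ put $\mathcal F_b=\{f:b(f)=b\}$ and
$$W_n(b)=\sup\Big\{\sum_j\min\big(b'_j,\tau_j(n)\big):\ b'\in\mathcal B,\ |b'_j-b_j|\le\tau_j(n)\text{ for all }j\Big\}.$$

**Theorem 4.** There is $C$, depending only on $\alpha$ and the basis, such that for every $\mathcal B$ and $n$:

(a) $R_n(\mathcal F_b)\ge C^{-1}W_{Cn}(b)$ for every $b\in\mathcal B$.

(b) A single honest band has width at most $C\,W_{n/C}(b(f))$ with probability at least $1-\alpha$, for every $f\in\mathcal F$.

**Corollary 5.** Let $b_j=2^{-j\gamma}$ with $\gamma>0$, and $r_n=(\log n/n)^{\gamma/(2\gamma+1)}$. The implied constants below depend only on $\gamma$ and the basis.

(a) *Self-similarity.* Let $0<\varepsilon\le1$. Let $\mathcal B$ consist of all $b'$ such that, for some $B,\gamma'>0$, we have $\varepsilon B2^{-j\gamma'}\le b_j'\le B2^{-j\gamma'}$ for all $j$. Then $W_n(b)\asymp\varepsilon^{-1/(2\gamma+1)}r_n$ for $n\ge n_0(\gamma,\varepsilon)$.

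(b) *Polished tail.* Let $L_0\ge(1-2^{-\gamma})^{-1}$. Let $\mathcal B$ consist of all $b'$ with $\sum_{i\ge j}b'_i\le L_0b'_j$ for all $j$. Then $W_n(b)\asymp L_0\,r_n$ for $n\ge n_0(\gamma)$.

Part (a) is the wavelet version of Armstrong's penalty. Part (b) answers his question for the supremum-norm form of the polished tail condition: the penalty is linear in the constant, at every smoothness.

### 2.4 Two further consequences

For a nonempty subset $\Theta$ of the unit sphere of $\mathbb R^N$, let $r(\Theta)$ be the infimum of all $r$ for which $\{0\}$ can be tested against $r\Theta$ with errors $(0.1,0.1)$ at $n=1$. Let
$$\kappa(\Theta)=\inf_\nu\|\langle\theta,\theta'\rangle\|_{\psi_1}.$$
Here $\nu$ ranges over all probability measures on $\Theta$, the vectors $\theta,\theta'$ are independent with law $\nu$, and $\psi_1$ denotes the subexponential norm. Abdalla, Paouris and Vershynin (2026, Proposition 2.1) prove $r(\Theta)\gtrsim\kappa(\Theta)^{-1/2}$. Their regularity condition for the reverse bound can be removed.

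**Corollary 6.** For every $\Theta$, $r(\Theta)\asymp\kappa(\Theta)^{-1/2}$, with universal constants.

Now let $\nu$ be any probability measure on $\mathbb R^{\mathbb N}$, and let $\theta\sim\nu$ be independent of $\xi$. The Gaussian field $\sum_i\theta_i\xi_i$ has covariance kernel $K(\theta,\theta')=\sum_i\theta_i\theta_i'$. It has a subcritical Gaussian multiplicative chaos over $\nu$ exactly when the law of $\theta+\xi$ is absolutely continuous with respect to that of $\xi$ (Shamov 2016).

Kahane conjectured that this holds if and only if $\iint e^{K/2}d\nu'd\nu'<\infty$ for some $\nu'$ equivalent to $\nu$; see Shamov (2016, §1.5). Sato and Tamashiro (1994) disproved sufficiency. The best general necessary condition we know is Shamov's, which gives all polynomial moments of $K$.

**Corollary 7.** If the law of $\theta+\xi$ is absolutely continuous with respect to that of $\xi$, there is a probability measure $\nu'$ equivalent to $\nu$ such that the series $K$ converges in $L^2(\nu'\otimes\nu')$ and
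$$\iint e^{K/2}\,d\nu'\,d\nu'<\infty .$$

The exponent $1/2$ is optimal. The kernel $s\log(1/|x-y|)$ on $[0,1]$ is subcritical for every $s<2$, whereas $|x-y|^{-1}$ has infinite energy for every probability measure on $[0,1]$.

## 3. Proof of Theorem 1

Convex duality gives a statistic with small second moment under the null and large mean under the alternative. This is not yet a test, because the mean may come from rare events. Lemma 9 shows that a smoothed square of the statistic must also be large with substantial probability.

**Lemma 8.** Let $S_0,S_1\subset\mathbb R^N$ be finite and nonempty, and $V=V_n(S_0,S_1)$. There is a statistic $T\ge0$ with
$$E^n_fT^2\le1/V\quad(f\in S_0),\qquad E^n_gT\ge1\quad(g\in S_1).$$

*Proof.* Write $p_\mu$ for the Lebesgue density of $P^n_\mu$. The ratio of any two mixtures over $S_0\cup S_1$ is at most $Ce^{C|y|}$, uniformly in the weights. By dominated convergence, $\int p_\nu^2/p_\mu$ is continuous in $(\mu,\nu)$ and may be differentiated under the integral along segments.

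Take a minimizing pair and let $L=p_\nu/p_\mu$. Moving $\nu$ towards the point mass at $g$ gives the derivative $2(E_g^nL-V)$. Moving $\mu$ towards the point mass at $f$ gives the derivative $V-E_f^nL^2$. Both are nonnegative, so $T=L/V$ works. ∎

**Lemma 9.** Let $m>n$, $v=1/n-1/m$ and $\lambda=n/(m-n)$, and suppose $\Psi(\lambda,\beta)<\infty$. For a Borel function $T\ge0$ on $\mathbb R^N$, put
$$Q(y)=E\big[T(y+\sqrt v\,\xi)^2\big].$$
If $P^m_g(Q\le q)\ge\beta$, then $E^n_gT\le\Psi(\lambda,\beta)\sqrt q$.

*Proof.* Let $u(y)=E\,T(y+\sqrt v\xi)$ and $U=\{Q\le q\}$. For $z\in U$ and $h=y-z$, a change of measure and Cauchy–Schwarz give
$$u(y)=E\Big[T(z+\sqrt v\xi)\,e^{\langle h,\xi\rangle/\sqrt v-|h|^2/(2v)}\Big]\le\sqrt q\;e^{|h|^2/(2v)}.$$
This is the Euclidean case of Wang's (1997) Harnack inequality. Taking the infimum over $z\in U$,
$$u(y)\le\sqrt q\,\exp\{\operatorname{dist}(y,U)^2/(2v)\}.$$

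Let $D=\operatorname{dist}(\xi,\sqrt m(U-g))$. Since $1/m+v=1/n$ and $mv=1/\lambda$,
$$E_g^nT=E\,u(g+\xi/\sqrt m)\le\sqrt q\;Ee^{\lambda D^2/2}.$$
The set $\sqrt m(U-g)$ has standard Gaussian measure at least $\beta$. The Gaussian isoperimetric inequality (Borell 1975) therefore gives
$$P(D>t)\le1-\Phi(\Phi^{-1}(\beta)+t),\qquad t\ge0.$$
So $D$ is stochastically dominated by $(Z-\Phi^{-1}(\beta))_+$, which proves the lemma. ∎

**Proof of (a).** For a test $\phi$ with errors $(\delta,\beta)$ and any priors, Cauchy–Schwarz gives
$$(1-\beta)^2\le(E^n_\nu\phi)^2\le\delta\int(dP^n_\nu/dP^n_\mu)^2\,dP^n_\mu.$$

**Proof of (b).** Put $a=\Phi^{-1}(\beta)$. If $m>2n$ then $\lambda<1$, so $\Psi$ is finite. If $m=2n$ and $a>0$, then
$$\Psi=\beta+\int_0^\infty e^{t^2/2}\Phi'(a+t)\,dt=\beta+\Phi'(a)/a.$$
If $m=3n$ then $\lambda=1/2$. Maurey's (1991) inequality $E\exp\{\operatorname{dist}(Z,U)^2/4\}\le1/P(Z\in U)$, with $U=(-\infty,a]$, gives $\Psi\le1/\beta$.

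Suppose first that $S_0$ and $S_1$ are finite. By sufficiency we may project onto their span. Take $T$ from Lemma 8 and $Q$ from Lemma 9, and reject when $Q(Y)\ge\Psi^{-2}$.

For $f\in S_0$ we have $E^m_fQ=E_f^nT^2\le1/V$. By Markov's inequality, the rejection probability is at most $\Psi^2/V$.

For $g\in S_1$ and $q<\Psi^{-2}$, we must have $P_g^m(Q\le q)<\beta$, since otherwise Lemma 9 would give $E^n_gT<1$. Letting $q\uparrow\Psi^{-2}$ shows that the acceptance probability is at most $\beta$.

Now let $S_0,S_1$ be arbitrary. The tests form a weak\* compact subset of $L^\infty(P^m_0)$. Since $P^m_f\ll P^m_0$ for all $f\in H$, each error constraint defines a weak\* closed set. Passing to subsets only increases $V_n$, so any finitely many of the constraints can be met. By compactness, all of them can be met. ∎

**Proof of (c).** Take $n=1$, $1<s<2/c$ and $S_0=\{0\}$. Let $S_1$ consist of $N$ orthogonal vectors of squared length $s\log N$. The uniform prior minimizes (1), so $V_1=1+(N^s-1)/N\to\infty$.

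At sample size $c$, the likelihood ratio $L$ of this prior is an average of $N$ independent lognormal variables of mean one. For $1<q<\min(2,2/(cs))$, the von Bahr–Esseen moment inequality gives
$$E_0|L-1|^q\le CN^{1-q+q(q-1)cs/2}\to0.$$
Hence the total variation distance between the mixture and the null tends to zero. ∎

We will use the theorem in the following form.

**Lemma 10.** If $V_n(S_0,S_1)\ge2$, then for every integer $k\ge1$ there is a test at sample size $3kn$ with both errors at most $2^{-k/3}$.

*Proof.* The claim is trivial if either set is empty. Otherwise, given priors $\mu,\nu$, apply Lemma 8 to their supports. An observation at sample size $kn$ is equivalent to $k$ independent observations at sample size $n$. The product of the $k$ values of $T$ has mean at least 1 under $\nu$ and second moment at most $2^{-k}$ under $\mu$. By Cauchy–Schwarz, $V_{kn}(S_0,S_1)\ge2^k$. Apply Theorem 1(b) with $\beta=2^{-k/3}$. ∎

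## 4. Proofs of Theorems 2 and 3

We use the standard reduction to testing. Let $\mu,\nu$ be priors on $\mathcal F$ with $d(f,g)>r$ for all $f\in\operatorname{supp}\mu$ and $g\in\operatorname{supp}\nu$. Suppose an honest set $\mathcal C$ has diameter at most $r$ with probability at least $1-\alpha$ under every $f\in\operatorname{supp}\mu$. Then the event $\mathcal E$ that $\mathcal C$ meets $\operatorname{supp}\nu$ satisfies
$$P^n_\nu(\mathcal E)\ge1-\alpha,\qquad P^n_\mu(\mathcal E)\le2\alpha.\tag{3}$$
The second bound holds because $\mathcal E$ cannot occur when $f\in\mathcal C$ and $\operatorname{diam}\mathcal C\le r$.

**Proof of Theorem 2.** (a) Let $r$ belong to the set defining $\omega_n(G)$. There are priors on $G$ and on $\{g\in\mathcal F:d(g,G)>r\}$ whose likelihood ratio has second moment below 3. If width $r$ were achievable on $G$, then (3) and Cauchy–Schwarz would make this second moment at least $(1-\alpha)^2/(2\alpha)\ge49/16$. This is a contradiction.

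(b) Choose $k$ with $2^{-k/3}\le\alpha$ and put $c=3k$. Let $r>\omega_n(\{f\})$. Use Lemma 10 to test $\{f\}$ against $\{g\in\mathcal F:d(g,f)>r\}$. Report $\mathcal F$ on rejection and $\{g\in\mathcal F:d(g,f)\le r\}$ otherwise. Points within distance $r$ of $f$ are always covered, and the others are covered whenever the test rejects. Under $f$, the diameter is at most $2r$ with probability at least $1-\alpha$.

(c) Let $r>\omega_n(G)$ and test $G$ against $\{g\in\mathcal F:d(g,G)>r\}$. On rejection report $\mathcal F$. Otherwise report the points of $\mathcal F$ within distance $A(r+\sup_Ge_n)$ of $\hat f_{cn}$. If $d(g,G)\le r$, then $e_{cn}(g)\le r+\sup_Ge_n$, so (E) gives coverage at $g$. The rest is as in (b). ∎

**Proof of Theorem 3.** Write $G_n(t)=\{f\in\mathcal F:w_n(f)\le t\}$. If the factor $s$ is achievable, then $R_n(G_n(t))\le st$. So $\Gamma\le\Gamma^*$ by Theorem 2(a).

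For the other bound we test at all scales with summable errors, an idea from Donoho and Liu (1991). Assume $\Gamma<\infty$ and fix $n<\bar n$.

*The tests.* For $t>0$ and an integer $k\ge1$, put $n'=n/(3k)$, $t'=(3k)^pt$ and $G'=G_{n'}(t')$. By (2), $G_n(t)\subset G'$, and $e_n\le e_{n'}\le t'$ on $G'$. Since $e_n$ is 1-Lipschitz, every $g$ with $e_n(g)>(\Gamma+2)t'$ satisfies
$$d(g,G')>(\Gamma+1)t'>\omega_{n'}(G').$$
Lemma 10 therefore gives a test $\phi_{t,k}$ at sample size $n$, with both errors at most $2^{-k/3}$, of
$$G_n(t)\qquad\text{against}\qquad\{g\in\mathcal F:e_n(g)>(\Gamma+2)(3k)^pt\}.$$

*The confidence set.* Choose $k_0$ with $\sum_{k\ge k_0}2^{-k/3}\le\alpha/2$. Call $t\in2^{\mathbb Z}$ *accepted* if no $\phi_{t,k}$ with $k\ge k_0$ rejects. Let $\hat t$ be the infimum of the accepted values, or $\infty$ if there are none. Put
$$D=(\Gamma+2)\sup_{i\ge0}2^{-i}\big(3(k_0+i)\big)^p,\qquad \mathcal C=\{g\in\mathcal F:d(g,\hat f_n)\le AD\hat t\}.$$

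*Coverage.* Let $g$ be the true function, and let $t_0$ be the largest element of $2^{\mathbb Z}$ with $Dt_0<e_n(g)$. For each $i\ge0$, the function $g$ lies in the alternative of $\phi_{2^{-i}t_0,\,k_0+i}$. With probability at least $1-\alpha/2$, all these tests reject. In that case $\hat t\ge2t_0$, so $D\hat t\ge e_n(g)$. Together with (E), this gives coverage $1-\alpha$.

*Width.* Let $f$ be the true function, with $w_n(f)<\infty$. The smallest $t\in2^{\mathbb Z}$ with $t\ge w_n(f)$ is accepted with probability at least $1-\alpha/2$. In that case $\operatorname{diam}\mathcal C\le4AD\,w_n(f)$. ∎

## 5. The supremum norm

We use standard properties of the basis (Giné and Nickl 2016, §4.3):

- Level $j$ has at most $2^{j+1}$ elements.
- $\|f\|_\infty\le C\sum_jb_j(f)$.
- The projections onto the levels up to $j$ are uniformly bounded in supremum norm.
- Away from the boundary, $\psi_{jk}(x)=2^{j/2}\psi(2^jx-k)$, with $\psi$ continuous and compactly supported.

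Note also that $\sqrt2\le\tau_{j+1}/\tau_j\le2$. By a union bound, for some $A_0=A_0(\alpha)$ the event
$$\mathcal E_0=\big\{|Y_{jk}-f_{jk}|\le A_0\sqrt{j/n}\ \text{ for all }j,k\big\}$$
has probability at least $1-\alpha/2$.

### 5.1 Condition (E)

This is Lepski's argument. For bounded $f$, let $\delta_j$ be the supremum-norm distance from $f$ to the span of the levels up to $j$. Put
$$e_n(f)=\inf_j\big(\delta_j+\tau_j(n)\big).$$
This is 1-Lipschitz in $f$ and nonincreasing in $n$. On $\mathcal E_0$, the projection estimators $\tilde f_j$ satisfy $\|\tilde f_j-f\|_\infty\le A_1(\delta_j+\tau_j)$ for a constant $A_1$.

Let $j^*$ be the first level with $\delta_j\le\tau_j$. For $j<j^*$ we have $\delta_j>\tau_{j^*-1}\ge\tau_{j^*}/2$. Hence $\tau_{j^*}\le2e_n(f)$.

Let $\hat\jmath$ be the first $j$ such that $\|\tilde f_j-\tilde f_l\|_\infty\le4A_1\tau_l$ for all $l\ge j$, or $j_0$ if there is none. On $\mathcal E_0$ the level $j^*$ has this property, so
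$$\|\tilde f_{\hat\jmath}-f\|_\infty\le6A_1\tau_{j^*}\le12A_1e_n(f).$$
This proves (E).

For a sufficiently regular basis, $\delta_j\le CB2^{-j\gamma}$ on the Hölder ball with parameters $(\gamma,B)$. Given a family of such balls, let $w_n(f)$ be the infimum of $CB2^{-j\gamma}+\tau_j(n)$ over all $j$ and all balls containing $f$. This is the usual adaptive minimax target, and it satisfies (2) with $p=1/2$.

### 5.2 Proof of Theorem 4

**Upper bound.** We intersect $\mathcal F$ with a multiscale confidence region, in the spirit of Dümbgen (2003):
$$\mathcal C=\{g\in\mathcal F:|Y_{jk}-g_{jk}|\le A_0\sqrt{j/n}\ \text{ for all }j,k\}.$$
On $\mathcal E_0$ this set contains $f$. On the same event, with $n'=n/(4A_0^2)$, every $g\in\mathcal C$ satisfies
$$|b_j(g)-b_j(f)|\le b_j(g-f)\le\tau_j(n').$$
It follows that $b_j(g-f)\le\min(b_j(f),\tau_j(n'))+\min(b_j(g),\tau_j(n'))$. Summing over $j$ gives $\|g-f\|_\infty\le CW_{n'}(b(f))$.

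**Lower bound.** Let $M$ be a large constant and write $\tau_j=\tau_j(Mn)$. Fix $b'\in\mathcal B$ with $|b_j'-b_j|\le\tau_j$ for all $j$. Put $s_j=\min(b'_j,\tau_j)$ and $\sigma=\sum_js_j$. We show $R_n(\mathcal F_b)\gtrsim\sigma$, and may assume $\sigma>0$.

Let $J$ be the first level with $\sum_{j\le J}\tau_j>\sigma/2$. Then $\sum_{j\ge J}s_j\ge\sigma/2$ and $\sigma\le7\tau_J$. Choose $J_1\ge J$ so large that
$$\sigma_1:=\sum_{j=J}^{J_1}s_j\ge\sigma/4,\qquad n\sum_{j>J_1}2^{-j}(b_j-b_j')^2\le1/M.$$
We use the left half of $[0,1]$ to fix the profiles, and the right half to hide a peak.

*The peak.* Fix an integer $k_*$ with $c_\psi=\int_{k_*}^{k_*+1}|\psi|>0$. For $x\in[5/8,7/8)$ let $k_j(x)=\lfloor2^jx\rfloor-k_*$ and
$$z_x=\sum_{j=J}^{J_1}\pm\,2^{-j/2}s_j\,\psi_{j,k_j(x)},$$
with signs chosen so that every term is nonnegative at $x$. Since $j_0$ is large, these wavelets are supported in $(1/2,1)$.

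The average of $z_x(x)$ over $x$ is $c_\psi\sigma_1$, and $z_x(x)\le\|\psi\|_\infty\sigma_1$. So $z_x(x)\ge c_\psi\sigma_1/2$ on a set of Lebesgue measure at least $c_\psi/(8\|\psi\|_\infty)$. Let $X$ be uniform on that set. The random function $z_X$ takes finitely many values.

*The priors.* Let $I_j$ index $2^{j-2}$ wavelets of level $j$ supported in $[0,1/2)$. Let $U_j$ be uniform on $I_j$ for $j\le J_1$, and a fixed element of $I_j$ for $j>J_1$. Take $X$ and all the $U_j$ independent. Define
$$h=\sum_j\sum_{k\in I_j}2^{-j/2}\min(b_j,b_j')\,\psi_{jk},$$
$$f=h+\sum_j2^{-j/2}(b_j-b_j')_+\psi_{j,U_j},\qquad g=h+\sum_j2^{-j/2}(b'_j-b_j)_+\psi_{j,U_j}+z_X.$$
Let $\mu$ and $\nu$ be the laws of $f$ and $g$. We always have $b(f)=b$ and $b(g)=b'$. Since $f$ vanishes on $(1/2,1)$, the two supports are at distance at least $c_\psi\sigma/8$.

*Both mixtures are close to $P^n_h$.* By independence and orthogonality, the energy (1) about $h$ factorizes. Since $n2^{-j}\tau_j^2=j/M$, the $U_j$ contribute at most
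$$e^{1/M}\prod_j\big(1+2^{2-j}(e^{j/M}-1)\big).$$

For an independent copy $X'$, we have $\langle z_X,z_{X'}\rangle=0$ unless $k_J(X)=k_J(X')$. This event has probability at most $C2^{-J}$. In all cases $n\langle z_X,z_{X'}\rangle\le n2^{-J}\sigma^2\le49J/M$. So the peak contributes at most
$$1+C2^{-J}(e^{49J/M}-1).$$

Both factors tend to 1 as $M\to\infty$, uniformly in $J$. Fix $M$ so that their product is at most $5/4$. Each mixture is then within total variation distance $1/4$ of $P^n_h$, so the two are within $1/2$ of each other. If a width $r<c_\psi\sigma/8$ were achievable on $\mathcal F_b$, then (3) would put them at distance at least $1-3\alpha\ge5/8$. Hence $R_n(\mathcal F_b)\ge c_\psi\sigma/8$. Take the supremum over $b'$. ∎

### 5.3 Proof of Corollary 5

Write $\tau_j=\tau_j(n)$, and let $J$ be the first level with $b_J\le\tau_J$. For large $n$, $J\asymp\log n$ and $b_J\asymp\tau_J\asymp r_n$.

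(a) For $\gamma'$ near $\gamma$ and $n$ large, summing the two geometric tails gives
$$\sum_j\min\big(\tau_j,\ \varepsilon^{-1}r_n2^{-(j-J)\gamma'}\big)\asymp\varepsilon^{-1/(2\gamma'+1)}r_n.\tag{4}$$

The profile $b'_j=\min(b_j/\varepsilon,\ b_j+\tau_j)$ lies in $\mathcal B$, with $B=1/\varepsilon$ and $\gamma'=\gamma$. It is admissible in the definition of $W_n(b)$, and $\min(b_j',\tau_j)=\min(b_j/\varepsilon,\tau_j)$. So (4) gives the lower bound.

Conversely, every admissible $b'$ is within a factor 2 of $b$ at all levels $j\le J-3$. Comparing levels $j_0$ and $J-3$ gives $|\gamma'-\gamma|\le\log_2(4/\varepsilon)/(J-3-j_0)$, which tends to zero. Self-similarity then gives $b'_j\lesssim\varepsilon^{-1}r_n2^{-(j-J)\gamma'}$. Apply (4).

(b) Every admissible $b'$ satisfies
$$\sum_j\min(b_j',\tau_j)\le\sum_{j<J}\tau_j+L_0(b_J+\tau_J)\lesssim L_0r_n.$$
For the lower bound, take $b'_j=b_j$ for $j\le J$ and $b'_j=b_J(1-1/L_0)^{j-J}$ for $j>J$. All ratios $b'_{j+1}/b'_j$ are at most $1-1/L_0$, so $b'\in\mathcal B$. For $j\ge J$, both $b_j$ and $b'_j$ lie in $[0,\tau_j]$. Hence $b'$ is admissible and $W_n(b)\ge\sum_{j\ge J}b_j'=L_0b_J$. ∎

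## 6. Proofs of Corollaries 6 and 7

**Proof of Corollary 6.** Only the upper bound on $r(\Theta)$ remains to be proved. Let $0<r<r(\Theta)/\sqrt{30}$. Since $2^{-10/3}<0.1$, Lemma 10 with $k=10$ forces $V_1(\{0\},r\Theta)<2$. So for some prior on $\Theta$, the overlap $X=\langle\theta,\theta'\rangle$ satisfies $Ee^{r^2X}<2$.

Every moment $EX^k=\|E\theta^{\otimes k}\|^2$ is nonnegative. Therefore
$$Ee^{r^2|X|}\le2E\cosh(r^2X)\le2Ee^{r^2X}<4.$$
This gives $\kappa(\Theta)\lesssim r^{-2}$. Let $r\uparrow r(\Theta)/\sqrt{30}$.

Allowing randomized tests makes no difference here. Indicators are weak\* dense among tests, the Gaussian densities involved form a relatively compact set in $L^1$, and $2^{-10/3}$ is strictly below $0.1$. ∎

**Proof of Corollary 7.** We use the notation $P^n_\theta$ for all $\theta\in\mathbb R^{\mathbb N}$. Let $L_N$ be the likelihood ratio of $P^1_\nu$ to $P^1_0$ on the first $N$ coordinates. It is a nonnegative $P^1_0$-martingale. So $\sup_NL_N<\infty$ almost surely under $P_0^1$, and hence under $P^1_\nu$. Therefore the sets
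$$B_M=\{\theta:P^1_\theta(\sup\nolimits_NL_N\le M)\ge3/4\},\qquad M=1,2,\dots,$$
increase to a set of full $\nu$-measure.

Fix $N$, $M$ and a bounded Borel function $T\ge0$ on $\mathbb R^N$. Define $Q$ as in Lemma 9, with $n=1/2$ and $m=1$. Put $s_\theta=E^1_\theta[Q\,1\{L_N\le M\}]$. For $\theta\in B_M$, Markov's inequality gives
$$P^1_\theta(Q\le8s_\theta)\ge3/4-1/8=5/8.$$
By Lemma 9, $(E^{1/2}_\theta T)^2\le C_0s_\theta$, where $C_0=8\Psi(1,5/8)^2<\infty$. Hence
$$\Big(\int_{B_M}E_\theta^{1/2}T\,d\nu\Big)^2\le C_0\,E^1_0\big[QL_N1\{L_N\le M\}\big]\le C_0M\,E^{1/2}_0T^2 .$$
By duality, the density of $\int_{B_M}P^{1/2}_\theta d\nu$ on the first $N$ coordinates has norm at most $\sqrt{C_0M}$ in $L^2(P_0^{1/2})$.

Let $\nu'$ be the probability measure proportional to $\sum_M2^{-M}\nu|_{B_M}$. It is equivalent to $\nu$. Let $\ell_N$ be the likelihood ratio of $P^{1/2}_{\nu'}$ to $P_0^{1/2}$ on the first $N$ coordinates, and let $K_N=\sum_{i\le N}\theta_i\theta_i'$. By Tonelli's theorem and the triangle inequality,
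$$\sup_N\iint e^{K_N/2}\,d\nu'd\nu'=\sup_N\|\ell_N\|_2^2<\infty.$$

Since $\ell_N\in L^2$, each coordinate $\theta_i$ is square integrable under $\nu'$. Bessel's inequality for $\ell_N$ and the Hermite polynomials of degree two gives $\sum_{i,j}(\int\theta_i\theta_j\,d\nu')^2<\infty$. For $N'<N$,
$$\iint(K_N-K_{N'})^2\,d\nu'd\nu'=\sum_{N'<i,j\le N}\Big(\int\theta_i\theta_j\,d\nu'\Big)^2.$$
So $K_N$ converges in $L^2(\nu'\otimes\nu')$. Fatou's lemma along an almost surely convergent subsequence completes the proof. ∎
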